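\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\MM}{\mathbf{M}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\bO}{\overline{\mathcal{O}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
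\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\FF}{\mathrm{FF}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GH}{\mathrm{GH}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\dJ}{\mathrm{dJ}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\tX}{\widetilde{X}}
\DeclareMathOperator{\Hh}{H}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator*{\colim}{colim}

\title{$\QQ_p$-local systems of small rank on simply connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a $\QQ_p$-local system of rank $r$ on a simply connected smooth projective $p$-adic variety is pulled back from a projective variety of dimension at most $r-1$, provided that its geometric Sen operator is nilpotent. This condition is automatic on rationally connected varieties and for local systems defined over a $p$-adic field. In particular, de Jong's fundamental group of $\PP^n$ has no nontrivial $\QQ_p$-representation of dimension at most $n$. We also obtain a Lefschetz hyperplane theorem in the optimal range of ranks. These results follow from a bound on the dimension of projective subvarieties of admissible period domains, which we prove by computing coherent cohomology along the Bruhat--Tits building.
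\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

Let $C$ be a complete algebraically closed extension of $\QQ_p$ and let $X$ be a smooth projective variety over $C$. The $\ZZ_p$-local systems on the analytification of $X$ are the representations of the algebraic fundamental group. They are therefore trivial when $X$ is simply connected, and they obey the Lefschetz hyperplane theorem.

A $\QQ_p$-local system need not contain a $\ZZ_p$-lattice. Such local systems are the continuous representations of a larger group $\pi_1^{\dJ}(X)$, introduced by de Jong in \cite{dJ95}. Using the period map of Gross--Hopkins \cite{GH94}, he exhibited a local system $\LL_{\GH}$ of rank $n+1$ on $\PP^n$ whose monodromy group is $\SL_{n+1}(\QQ_p)$. By pullback along a finite map to $\PP^n$, every $X$ of dimension $n\geq 1$ carries a nontrivial local system of rank $n+1$, even if it is simply connected.

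This raises two questions. Are there nontrivial local systems of smaller rank, already on $\PP^n$? And what remains of the Lefschetz theorem? In this paper we answer both for simply connected varieties, under the following condition. Recall from \cite{Pan22,RC} that a local system $\LL$ has a \emph{geometric Sen operator}, which is a Higgs field $\LL\otimes\hO\to\LL\otimes\hO\otimes\Omega^1_X(-1)$.

\begin{definition}
A $\QQ_p$-local system on $X$ is \emph{nilpotent} if its geometric Sen operator is nilpotent.
\end{definition}

If $X$ has no nonzero symmetric differentials, then \emph{every} local system on $X$ is nilpotent (Lemma~\ref{lem:nilpotent}). This covers rationally connected varieties \cite[Ch.~IV]{Kol96} and smooth hypersurfaces of dimension at least two \cite{Sak79}. On an arbitrary $X$, every local system defined over a $p$-adic field is nilpotent.

\begin{theorem}[Dimension bound]\label{thm:main}
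Let $X$ be a simply connected smooth projective variety over $C$ and let $\LL$ be a nilpotent $\QQ_p$-local system of rank $r\geq 1$ on $X$. Then there are a projective variety $Z$ with
\[
\dim Z\leq r-1,
\]
a morphism $g\colon X\to Z$, and a $\QQ_p$-local system $\LL_Z$ on $Z$ such that $\LL\simeq g^*\LL_Z$.
\end{theorem}

The local system $\LL_\GH$ on $\PP^{r-1}$ attains the bound. For varieties of Picard number one, the theorem determines the smallest possible rank.

\begin{corollary}\label{cor:minimal}
Let $X$ be a simply connected smooth projective variety over $C$ of dimension $n\geq 1$ and Picard number one. Then the smallest rank of a nontrivial nilpotent $\QQ_p$-local system on $X$ is $n+1$.

In particular, let $X$ be $\PP^n$, a Fano variety of Picard number one, or a smooth hypersurface of dimension $n\geq3$. Then every continuous homomorphism $\pi_1^{\dJ}(X)\to\mathrm{GL}_n(\QQ_p)$ is trivial.
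\end{corollary}

Thus $\LL_\GH$ does not extend from a hyperplane $\PP^{n-1}$ to $\PP^n$ for any $n\geq 2$, and no Lefschetz theorem can hold in all ranks at once. It does hold when the rank is small compared to the dimension.

\begin{theorem}[Lefschetz theorem]\label{thm:lefschetz}
Let $X$ be a simply connected smooth projective variety over $C$, let $H\subset X$ be a smooth ample divisor, and let $r\geq 1$. If $\dim H\geq r+1$, then restriction to $H$ is an equivalence between the groupoids of nilpotent $\QQ_p$-local systems of rank $r$ on $X$ and on $H$.
\end{theorem}

\begin{example}
The inequality in Theorem~\ref{thm:lefschetz} is optimal for every $r\geq2$. Let $X$ be the $\PP^r$-bundle of line quotients of $\cO(1)^{2}\oplus\cO(2)^{r-1}$ over $\PP^1$. The surjection $\cO(1)^2\to\cO(2)$, whose kernel is trivial, defines an ample divisor $H\simeq\PP^1\times\PP^{r-1}$ of dimension $r$. The pullback of $\LL_\GH$ from $\PP^{r-1}$ to $H$ does not extend to $X$, because by Corollary~\ref{cor:minimal} an extension would be trivial on each fiber $\PP^r$.
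\end{example}

We do not treat local systems that fail to be nilpotent. As explained above, this restriction is empty for $\PP^n$ and for the other varieties named in Corollary~\ref{cor:minimal}.

\subsection{Period domain perspective}

Let $\cF$ be a vector bundle of rank $r$ on the Fargues--Fontaine curve $\FF_C$, with fiber $\cF_\infty$ at the distinguished point. Each $a$-dimensional quotient of $\cF_\infty$ gives a modification $\cE\subset\cF$. The \emph{admissible locus} is the open subspace of the analytic Grassmannian on which $\cE$ is semistable of slope zero. It carries a $\QQ_p$-local system of rank $r$. When $\cF$ comes from a $p$-divisible group, it is the image of the Rapoport--Zink period map \cite{SW13}.

\begin{theorem}[{see Theorem~\ref{thm:core}}]\label{thm:grassmannian}
A closed subvariety of the Grassmannian whose analytification lies in the admissible locus has dimension at most $r-1$.
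\end{theorem}

Theorem~\ref{thm:core} proves the same bound for modifications of arbitrary type, with the Grassmannian replaced by the affine Grassmannian. This generality is needed for Theorem~\ref{thm:main}.

\begin{remark}
Rapoport \cite{Rap18} classified the period maps that are surjective. For $\mathrm{GL}_r$, the Grassmannian must then be a projective space or a point. This is the case of Theorem~\ref{thm:grassmannian} in which the subvariety is the whole Grassmannian. The theorem has no analog for the weakly admissible locus, which is the whole Grassmannian when $\cF$ is stable of degree $a$.

On the algebraic side, Tango \cite{Tan74} showed that every morphism from $\PP^n$ to a Grassmannian of $C^r$ is constant if $r\leq n$. This gives Corollary~\ref{cor:minimal} for those local systems on $\PP^n$ that are already known to come from a Grassmannian. For general $X$ there is no purely algebraic obstruction of this size, since the Grassmannians of $C^r$ have dimension up to $\lfloor r^2/4\rfloor$.
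\end{remark}

\subsection{Idea of the proof}

The number $r-1$ in Theorem~\ref{thm:main} is the dimension of the Bruhat--Tits building of $\SL_r(\QQ_p)$. We reach it in three stages.

\subsubsection{Construction of a period map}
The Riemann--Hilbert correspondence attaches to $\LL$ a flat connection over $B_\dR$. It is due to Liu--Zhu \cite{LZ17} in the arithmetic case, with extensions in \cite{GMW,LMNQ}. If $X$ is simply connected, the connection is trivial, and we obtain a map $g$ from $X$ to an affine Grassmannian; period maps of this kind are studied in \cite{How,HK}. To recover $\LL$ from $g$, we use the finiteness of cohomology on the Fargues--Fontaine curve, proved by Ansch\"utz--Le~Bras--Mann \cite{ALBM} and by Li--Nizio\l--Reinecke--Zavyalov \cite{LNRZ}. It spreads the trivialization from the punctured formal neighborhood of $\infty$ to the complement of $\infty$. The variety $Z$ is the image of $g$.

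\subsubsection{Vanishing on spaces of lattices}
The $\ZZ_p$-lattices in $\LL_Z$ form an infinite \'etale cover of $Z$. We exhaust it by quasi-compact opens $W$ on which the coherent sheaves of $Z$ have no higher cohomology. This is a weak form of the Stein property, which Hansen \cite{Han} conjectured for local Shimura varieties. The proof follows the pattern of Grauert's criterion \cite{Gra62}. Periods at a point of the curve other than $\infty$ show that the special fiber of $W$ is proper over an affine scheme. Periods at $\infty$ give a line bundle whose inverse is big but which has a nef formal model over $W$. The use of Hodge--Tate lattices to build positive formal models is borrowed from Scholze \cite{Sch15}.

\subsubsection{The building}
As in the work of Schneider--Stuhler \cite{SS97}, the chain complex of the building provides a resolution of length $r-1$. Together with the vanishing above, it shows that coherent cohomology on $Z$ vanishes in degrees $\geq r$. Since $Z$ is projective, this bounds its dimension.

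\subsection*{Organization of the paper}
Period maps are constructed in \S\ref{sec:period}. The vanishing theorem, which is the heart of the argument, occupies \S\ref{sec:lattices}; it depends only on \S\ref{ssec:horizontal}. The theorems stated above are deduced in \S\ref{sec:bound}.

\subsection*{Notation}
We write $\fm$ for the maximal ideal of $\cO_C$ and $k$ for its residue field. Varieties are integral, and \emph{simply connected} refers to the algebraic fundamental group. We use one letter for a variety, its analytification, and its diamond. A \emph{geometric point} is a map from $\Spa(C',\cO_{C'})$, where $C'/C$ is complete and algebraically closed. Local systems and period sheaves live on the $v$-site, whose structure sheaves are $\hO^+\subset\hO$. Formal models are flat and of topologically finite type over $\cO_C$.

Fix a compatible system $\varepsilon\in C^\flat$ of primitive $p$-power roots of unity and put $t=\log[\varepsilon]$. We have the period rings $B_\dR^+$, $B_\dR$, $B_e$, $B_I$ of $C$ and the corresponding sheaves $\BB_\dR^+$, $\BB_\dR$, $\BB_e$, $\BB_I$. We also fix a coefficient field $C\subset B_\dR^+$, with no continuity requirement, so that $B_\dR^+=C[[t]]$. For a smooth projective variety $X$, set $\tX=X\times_C\Spec C[[t]]$.

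For a classical point $y$ of $\FF_C$, we choose an untilt $C_y$ of $C^\flat$ representing it. The sheaves $\hO_y^+\subset\hO_y$ send a perfectoid space $S$ to the functions on the untilt of $S^\flat$ over $C_y$. We write $B_y^+$ and $\BB_y^+$ for the associated de Rham period ring and sheaf, and $\xi_y$ for a uniformizer of $B_y^+$.

A \emph{bundle on $\FF_X$} is a compatible family of vector bundles on the curves $\FF_S$, for $S$ perfectoid over $X$. We use the following standard facts.
\begin{itemize}[leftmargin=*]
\item The functor $\LL\mapsto\LL\otimes\cO_{\FF}$ identifies $\QQ_p$-local systems on $X$ with the bundles on $\FF_X$ that are semistable of slope zero at every geometric point \cite{KL15}, \cite[Cor.~II.2.20]{FS}.
\item A finite free $B_e$-module $D$ and a $\BB_\dR^+$-lattice $\MM\subset D\otimes\BB_\dR$ glue to a bundle $\cE(D,\MM)$ on $\FF_X$ \cite[\S8.9]{KL15}.
\item The $\BB_y^+$-lattices in a fixed free module form a separated $v$-sheaf \cite[\S19.1]{SW20}. Two lattices are equal if they agree at all geometric points.
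\end{itemize}

\section{Period maps}\label{sec:period}

This section attaches a subvariety of an affine Grassmannian to each nilpotent local system on a simply connected variety. Unless stated otherwise, $X$ is a smooth projective variety over $C$.

\subsection{Horizontal lattices}\label{ssec:horizontal}

A \emph{$t$-connection} on a vector bundle $N$ over $\tX$ is an integrable $C[[t]]$-linear map $\nabla\colon N\to N\otimes\Omega^1_X$ with $\nabla(fn)=f\nabla(n)+tn\otimes df$. It reduces to a Higgs field on $N/tN$. We call it \emph{nilpotent} if this Higgs field is nilpotent.

\begin{construction}\label{con:S}
Let $(N,\nabla)$ be a nilpotent $t$-connection. Let $S$ be an affinoid perfectoid space mapping to an affine open of $X$ with \'etale coordinates $T_1,\dots,T_d$. By smoothness, the map $\Spec\hO(S)\to X$ lifts to a $C[[t]]$-morphism $\tilde x\colon\Spec\BB_\dR^+(S)\to\tX$. We put $\bS(N)(S)=\tilde x^*N$.

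If $\tilde x'$ is another lift, then $\delta_i=\tilde x'(T_i)-\tilde x(T_i)$ is divisible by $t$. The Taylor series
\[
n\longmapsto\sum_\alpha\frac{(\delta/t)^\alpha}{\alpha!}\,\nabla^\alpha(n)
\]
converges $t$-adically by nilpotence, and it identifies $\tilde x'^*N$ with $\tilde x^*N$. We obtain a finite locally free $\BB_\dR^+$-module $\bS(N)$ on $X$.

The same formula sends a nilpotent Higgs bundle $E$ to an $\hO$-vector bundle $\bS(E)$. Both functors are exact and commute with tensor operations and with pullback. Moreover, $\bS(N)/t=\bS(N/tN)$, and $\bS(E)=E\otimes\hO$ if the Higgs field of $E$ is zero.
\end{construction}

Let $V$ be an $r$-dimensional vector space over $C((t))$ and let $\Gr$ be the affine Grassmannian of lattices in $V$, an ind-projective ind-scheme over $C$. A morphism $g\colon X\to\Gr$ is the same as a vector bundle $N$ on $\tX$ with an identification $N[1/t]=V\otimes\cO_{\tX}[1/t]$.

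\begin{definition}
The morphism $g$ is \emph{horizontal} if $N$ is stable under $t\cdot d$. A projective subvariety of $\Gr$ is \emph{horizontal} if it is the image of a horizontal morphism from a smooth projective variety.
\end{definition}

If $g$ is horizontal, then the $t$-connection $t\cdot d$ on $N$ is nilpotent. Indeed, $N$ lies between two constant lattices, so a long product of operators $t\,\partial/\partial T_i$ maps $N$ into $tN$. Hence we get a lattice $\bS(N)\subset V\otimes\BB_\dR$.

\begin{lemma}\label{lem:descent}
Let $Z\subset\Gr$ be a horizontal subvariety. Then:
\begin{enumerate}[label=\upshape(\roman*),leftmargin=*]
\item every morphism $X'\to Z$ from a smooth projective variety is horizontal;
\item there is a unique $\BB_\dR^+$-lattice $\MM_Z\subset V\otimes\BB_\dR$ on $Z$ whose pullback to each such $X'$ is the lattice $\bS(N')$ attached to $X'\to\Gr$.
\end{enumerate}
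\end{lemma}

\begin{proof}
Let $g\colon X\to Z$ be horizontal and surjective.

(i) Resolve a component of $X'\times_ZX$ that dominates $X'$. We get a smooth projective $X''$ that surjects onto $X'$ and whose map to $Z$ factors through $X$. This map is therefore horizontal. Horizontality is the vanishing of a $1$-form with values in a vector bundle, and this form commutes with pullback. So it descends from $X''$ to $X'$ by generic smoothness.

(ii) Let $x\in X'(C')$ be a geometric point. Extend the coefficient field of $B_\dR^+$ to a coefficient field $C'\subset B_\dR^+(C')$. This provides a lift of $x$ to $\tX'$, and shows that $\bS(N')_x$ is the lattice in $V\otimes C'((t))$ given by the image of $x$ in $Z(C')$. In particular, the two pullbacks of $\bS(N)$ to $X\times_ZX$ agree. Since $g$ is a $v$-cover, $\bS(N)$ descends to $Z$. The assertion about $X'$ can again be checked at geometric points.
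\end{proof}

\begin{definition}
Let $D$ be a free $B_e$-module of rank $r$ and put $V=D\otimes B_\dR$. A horizontal subvariety $Z\subset\Gr$ is \emph{admissible} if $\cE(D,\MM_Z)$ is semistable of slope zero at every geometric point of $Z$. In that case, $\LL_Z$ denotes the corresponding $\QQ_p$-local system.
\end{definition}

\begin{example}\label{ex:minuscule}
Write a vector bundle on $\FF_C$ as $\cF=\cE(D,\Lambda)$. The lattices $N$ with $t\Lambda\subset N\subset\Lambda$ form the Grassmannians of $\cF_\infty=\Lambda/t\Lambda$. Each subvariety $Z$ of these Grassmannians is horizontal, because $t\cdot dN\subset t\Lambda\otimes\Omega^1$. The bundle $\cE(D,\MM_Z)$ is the tautological modification of $\cF$.

Take $\cF=\cO(1/r)$ and let $Z=\PP^{r-1}$ parametrize the line quotients of $\cF_\infty$. The modifications have degree zero. A subbundle of positive degree would have slope greater than $1/r$, which is impossible inside $\cF$. Hence $Z$ is admissible. Its local system is $\LL_\GH$ \cite{SW13}.
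\end{example}

\subsection{Digression: the nilpotent Riemann--Hilbert correspondence}

We first recall what we need about geometric Sen operators. By \cite[Th.~1.0.3]{RC}, every $\hO$-vector bundle $\cV$ on a smooth rigid space carries a Higgs field $\theta_\cV$. It is functorial in $\cV$ and in the space, it is Galois equivariant, and it vanishes if $\cV$ comes from an analytic vector bundle.

It has the following local description; see \cite{Fal05}, \cite[Th.~6.5]{Heu} and \cite{RC}. The space has an \'etale cover by affinoids $U=\Spa(R,R^\circ)$ with toric coordinates $T_1,\dots,T_d$ and associated perfectoid cover $U_\infty=\Spa(R_\infty,R_\infty^+)$, with group $\Gamma=\bigoplus_i\ZZ_p\gamma_i$, such that
\begin{equation}\label{eq:local}
\cV(U_\infty)=E\otimes_RR_\infty,\qquad\gamma_i=\exp(\theta_i)\otimes\gamma_i.
\end{equation}
Here $E$ is a finite free $R$-module, and the commuting endomorphisms $\theta_i$ of $E$ are the components of $\theta_\cV$, up to normalization.

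\begin{lemma}\label{lem:nilpotent}
A $\QQ_p$-local system $\LL$ on $X$ is nilpotent in each of the following cases:
\begin{enumerate}[label=\upshape(\roman*),leftmargin=*]
\item $\Hh^0(X,\Sym^i\Omega^1_X)=0$ for all $i>0$;
\item $C$ is the completed algebraic closure of a complete discretely valued field $K$ with perfect residue field, and $X$ and $\LL$ are defined over $K$;
\item $\LL=g^*\LL_Z$ for a morphism $g$ from $X$ to an admissible variety $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coefficients of the characteristic polynomial of the Sen operator lie in the spaces $\Hh^0(X,\Sym^i\Omega^1_X)(-i)$ for $i>0$. We must show that they vanish. This is clear in case (i). In case (ii) they are Galois invariant, and $C(-i)$ has no nonzero invariants by Tate's theorem.

In case (iii), we have $\LL\otimes\hO=\bS(E)$ for a nilpotent Higgs bundle $E$. Over a dense Zariski open, $E$ is an iterated extension of bundles with zero Higgs field. There $\bS(E)$ is an iterated extension of analytic vector bundles. So the coefficients vanish on this open, and hence everywhere.
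\end{proof}

The next statement is known in various settings \cite{LZ17,GMW,LMNQ}. We give the argument in the form that we use.

\begin{proposition}\label{prop:RH}
Let $\MM$ be a finite locally free $\BB_\dR^+$-module on $X$ such that $\cV=\MM/t$ has nilpotent Sen operator. Then $\MM\simeq\bS(N)$ for a nilpotent $t$-connection $N$ on $\tX$.
\end{proposition}

\begin{proof}
\emph{Step 1. A period sheaf.} Let $\cO_n$ be the structure sheaf of the analytification of $\tX/t^n$ over $B_\dR^+/t^n$, viewed as an \'etale sheaf on the rigid space $X$. Let $U$ be as above, and lift its coordinates to $\widetilde T_i\in\lim_n\cO_n(U)$. For $S$ affinoid perfectoid over $U$, let $P(S)$ be the set of continuous $B_\dR^+$-algebra maps $\iota\colon\lim_n\cO_n(U)\to\BB_\dR^+(S)$ that lift $R\to\hO(S)$. Given $\iota_0\in P(S)$, the functions
\[
Y_i(\iota)=t^{-1}\log\bigl(\iota(\widetilde T_i)/\iota_0(\widetilde T_i)\bigr)
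\]
identify $P(S)$ with $\BB_\dR^+(S)^d$, because the coordinates are \'etale.

Let $\cA_n(S)=(\BB_\dR^+(S)/t^n)[Y_1,\dots,Y_d]$, regarded as a ring of functions on $P(S)$. By Taylor's formula, it is independent of the choices and is an $\cO_n(U)$-algebra. It carries the $t$-connection $\sum_i\partial/\partial Y_i\otimes d\log\widetilde T_i$, which extends $t\cdot d$ and is also independent of the choices. This defines a $v$-sheaf $\cA_n$ on $X$.

\emph{Step 2. Local triviality.} Over $U_\infty$ we take $\iota_0(\widetilde T_i)=[T_i^\flat]$, so that $\gamma_j(Y_i)=Y_i-\delta_{ij}$. The map $R\to R_\infty$ induces an isomorphism on continuous $\Gamma$-cohomology \cite[Lem.~4.5 and~5.5]{Sch13}. Filtering by the degree in $Y$, we get
\[
\RG_v(U,\cA_1)=\RG(\Gamma,R_\infty[Y])=\RG(\Gamma,R[Y])=R.
\]
In \eqref{eq:local} the $\theta_i$ are nilpotent, so $\exp(\sum_i\theta_iY_i)$ is a polynomial. It carries a basis of $E$ to a $\Gamma$-invariant basis of $(\cV\otimes\cA_1)(U_\infty)$. Thus $\cV\otimes\cA_1$ is a free $\cA_1$-module on $U$. Since $\Hh^1_v(U,\cA_1)=0$, induction on $n$ shows that this basis lifts to $(\MM\otimes\cA_n)(U)$ and that $\cA_n(U)=\cO_n(U)$.

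\emph{Step 3. Algebraization.} By Step 2, the pushforward $N_n$ of $\MM\otimes\cA_n$ to the \'etale site is a locally free $\cO_n$-module, compatibly in $n$, and
\[
N_n\otimes\cA_n\simeq\MM\otimes\cA_n.
\]
It inherits a $t$-connection, which is nilpotent because the $\partial/\partial Y_i$ are locally nilpotent. GAGA over the thickening $B_\dR^+/t^n$ follows from GAGA over $C$ by d\'evissage. Together with Grothendieck's existence theorem, it shows that the $N_n$ come from a $t$-connection $N$ on $\tX$. Evaluating the displayed isomorphism at $\iota\in P(S)$ gives $\iota^*N\simeq\MM(S)$. These isomorphisms are compatible with the Taylor series of Construction~\ref{con:S}.
\end{proof}

\subsection{Constancy away from infinity}

Our next task is to pass from the completion at $\infty$ to the rest of the curve. The two lemmas below say that a rigid space over $C$ has no nonconstant functions with values in another untilt.

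\begin{lemma}\label{lem:functions}
Let $y\neq\infty$ be a classical point of $\FF_C$ and let $U$ be a connected smooth rigid space over $C$. Then $\Hh^0_v(U,\hO_y)=C_y$.
\end{lemma}

\begin{proof}
Suppose first that $U$ is the torus $\{|T_1|=\dots=|T_d|=1\}$. Then $\hO_y(U_\infty)=C_y\langle T^{\pm1/p^\infty}\rangle$, and $\gamma_i$ multiplies $T^\alpha$ by the image of $[\varepsilon^{\alpha_i}]$ in $C_y$. If $\alpha_i\neq0$, this image is not $1$, since $t$ does not vanish at $y$. So the invariants are $C_y$. The closed polydisc $\mathbf{D}^d$ is a union of pairwise intersecting translates of the torus, so the lemma holds for it too.

In general, we may assume that $U$ is affinoid. Choose a finite surjection $U\to\mathbf{D}^d$ and let $U'$ be the normalization in a Galois closure, with group $G$. Then $U'\to\mathbf{D}^d$ and $G\times U'\to U'\times_{\mathbf{D}^d}U'$ are $v$-covers. For $a\in\Hh^0_v(U,\hO_y)$, the coefficients of $\prod_{\sigma\in G}(T-\sigma a)$ therefore descend to $\mathbf{D}^d$ and lie in $C_y$. So $a$ takes finitely many values, all in $C_y$. It is constant because $U$ is connected.
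\end{proof}

\begin{lemma}\label{lem:constant}
Let $y$ and $U$ be as in Lemma~\ref{lem:functions}, and let $\Lambda$ be a finite free $B_y^+$-module. Let $\MM\supset\Lambda\otimes\BB_y^+$ be a $\BB_y^+$-lattice on $U$ such that the quotient has the same length $e$ at every geometric point. Then $\MM$ is constant.
\end{lemma}

\begin{proof}
We use induction on $e$, the case $e=0$ being clear. Let $e>0$, and let $U'\subset U$ be the open locus where the map $\Lambda/\xi_y\otimes\hO_y\to\MM/\xi_y$ has its largest rank. Over $U'$, the kernel of this map is a nonzero subbundle of a trivial bundle. By Lemma~\ref{lem:functions}, it is constant on each connected component of $U'$. On such a component, $\MM$ thus contains a constant lattice strictly larger than $\Lambda$, and so it is constant by induction.

Let $\Lambda_0$ be the value of $\MM$ on one component. The locus in $U$ where $\MM=\Lambda_0\otimes\BB_y^+$ is closed. It lies in $U'$, since the rank above depends only on the lattice. It is therefore also open, and hence equal to $U$.
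\end{proof}

We will use the following finiteness theorem.

\begin{theorem}[{\cite[\S1.2]{ALBM}, \cite[Th.~1.3.4 and~1.3.5]{LNRZ}}]\label{thm:finiteness}
Let $\LL$ be a $\QQ_p$-local system on a smooth proper rigid space $X$ over $C$. For each closed interval $I\subset(0,\infty)$ with rational endpoints, $\RG_v(X,\LL\otimes\BB_I)$ is a perfect complex of $B_I$-modules. These complexes are compatible with restriction of $I$ and with Frobenius, so they define a perfect complex on $\FF_C$.
\end{theorem}

Let $\cF(\LL)$ be the degree zero cohomology sheaf of this complex. Nonzero elements of $B_I$ are nonzerodivisors on $\BB_I$, so $\cF(\LL)$ is torsion free and hence a vector bundle. Completing the perfect complex at a classical point $y$ gives
\begin{equation}\label{eq:stalk}
\cF(\LL)\otimes B_y^+=\Hh^0_v(X,\LL\otimes\BB_y^+).
\end{equation}

For connected $X$ we have $\Hh^0_v(X,\hO)=C$, and so $\Hh^0_v(X,\BB_\dR^+)=B_\dR^+$. Hence $\cF(\QQ_p)$ has rank one. Any point of $X$ splits off $\cO$ from it, so $\cF(\QQ_p)=\cO$. As $X$ is quasi-compact, this gives
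\begin{equation}\label{eq:constants}
\Hh^0_v(X,\BB_I)=B_I\qquad\text{and}\qquad\Hh^0_v(X,\BB_e)=B_e.
\end{equation}

\begin{proposition}\label{prop:period}
Let $X$ be simply connected and let $\LL$ be a nilpotent $\QQ_p$-local system of rank $r$ on $X$. Then there are a free $B_e$-module $D$ of rank $r$ and a horizontal morphism $g\colon X\to\Gr$ whose image $Z$ is admissible and satisfies $\LL\simeq g^*\LL_Z$.
\end{proposition}

\begin{proof}
\emph{Step 1. The morphism $g$.} By Proposition~\ref{prop:RH}, we have $\MM:=\LL\otimes\BB_\dR^+\simeq\bS(N)$. The operator $t^{-1}\nabla$ is a flat connection on the bundle $N[1/t]$ over $X_{C((t))}$. It is trivial by the theorem of Malcev and Grothendieck. Indeed, after descent to a finitely generated field and an embedding into $\mathbf{C}$, its monodromy group is a finitely generated linear group without nontrivial finite quotients.

Let $V$ be the space of flat sections. Then $N$ defines a horizontal morphism $g\colon X\to\Gr$, and $\MM[1/t]=V\otimes\BB_\dR$.

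\emph{Step 2. The determinant of $\LL$ is trivial.} We have $\QQ_p^\times=\ZZ\times\ZZ_p^\times$. A nontrivial torsor under either factor would give a connected finite \'etale cover of $X$ of degree greater than one.

\emph{Step 3. The module $D$.} Put $\cF=\cF(\LL)$ and $\cE=\LL\otimes\cO_\FF$, and consider the evaluation map $\mathrm{ev}\colon\cF\to\cE$ on $\FF_X$. By \eqref{eq:stalk}, we have $\cF\otimes B_\dR=V$. So $\cF$ has rank $r$, and $\mathrm{ev}$ becomes an isomorphism over $\BB_\dR$. By Step 2 and \eqref{eq:constants}, the determinant of $\mathrm{ev}$ is the pullback of a nonzero section $\delta$ of $(\det\cF)^{-1}$ on $\FF_C$.

Let $y\neq\infty$ be a classical point. The lattice $\LL\otimes\BB_y^+$ contains $\cF\otimes\BB_y^+$ with colength $\mathrm{ord}_y(\delta)$ at every geometric point. It is constant by Lemma~\ref{lem:constant}, and so it is generated by its global sections. Then \eqref{eq:stalk} forces $\mathrm{ord}_y(\delta)=0$.

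Thus $\mathrm{ev}$ is an isomorphism away from $\infty$. Let $D$ be the $B_e$-module of sections of $\cF$ with poles only at $\infty$; it is free because $B_e$ is a principal ideal domain. Then $\cE=\cE(D,\MM)=g^*\cE(D,\MM_Z)$. Every geometric point of $Z$ lifts to $X$, so $Z$ is admissible and $\LL\simeq g^*\LL_Z$.
\end{proof}

\section{Spaces of lattices}\label{sec:lattices}

In this section, $Z\subset\Gr$ is an admissible variety for a $B_e$-module $D$ of rank $r$, and $\LL=\LL_Z$. We allow $Z$ to be singular. Our aim is the vanishing statement of Proposition~\ref{prop:vanishing}.

\subsection{Bounded lattices}

The rank one lattice $\det\MM_Z$ is constant, so $\det\LL$ is trivial. Fix a trivialization, and let $\mathcal{T}\to Z$ be the $\SL_r(\QQ_p)$-torsor of bases of $\LL$ with determinant one. Fix also a classical point $y\neq\infty$ and a basis of $D$. This basis gives an isomorphism
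\begin{equation}\label{eq:periods}
\LL\otimes\hO_y\simeq\hO_y^{\,r}.
\end{equation}

\begin{construction}
For $1\leq j\leq r$, let $P_j=\ZZ_p^j\oplus p\ZZ_p^{r-j}\subset\QQ_p^r$. These lattices are the vertices of a chamber in the Bruhat--Tits building of $\SL_r(\QQ_p)$. For a nonempty subset $J\subset\{1,\dots,r\}$, let $K_J$ be the common stabilizer of the $P_j$ with $j\in J$, and put $Z_J=\mathcal{T}/K_J$.

By \cite[Lem.~10.13 and~15.6]{Sch17}, $Z_J$ is a rigid space, separated and \'etale over $Z$. It carries $\ZZ_p$-lattices $\LL_j\subset\LL$ for $j\in J$. For $m\geq0$, let
\[
W_{J,m}\subset Z_J
\]
be the open subspace on which \eqref{eq:periods} maps each $\LL_j$, $j\in J$, into $p^{-m}(\hO_y^+)^r$. These opens exhaust $Z_J$ as $m$ grows. For $J'\subset J$, the projection $Z_J\to Z_{J'}$ maps $W_{J,m}$ into $W_{J',m}$.
\end{construction}

For the rest of this section we fix $J$ and $m$ and write $W=W_{J,m}$.

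\begin{lemma}
The space $W$ is quasi-compact.
\end{lemma}

\begin{proof}
Choose a cover $S\to Z$ by an affinoid perfectoid space that trivializes $\mathcal{T}$. Then $Z_J\times_ZS$ is a disjoint union of copies of $S$, indexed by the cosets $hK_J$. The preimage of $W$ meets each copy in a rational subset.

Over $S$, the inverse of the matrix \eqref{eq:periods} has entries in $p^{-c}\hO_y^+(S)$ for some $c$. So the copy indexed by $hK_J$ can meet the preimage of $W$ only if $hP_j\subset p^{-m-c}\ZZ_p^r$ for $j\in J$. These $h$ form a compact subset of $\SL_r(\QQ_p)$, and hence only finitely many cosets occur.
\end{proof}

We now pass to formal models. Recall that $(W,\cO^+_W)$ is the inverse limit of the formal models $\fW$ of $W$ as a ringed space \cite[Th.~2.22]{Sch12}. Recall also that every point of a special fiber $\fW_k$ is the specialization of a rank one point of $W$ \cite[Prop.~2.4.4]{Ber90}.

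\begin{lemma}\label{lem:proper}
There is a formal model $\fW$ of $W$ with a proper morphism $\fW_k\to\mathbf{A}^N_k$ for some $N$.
\end{lemma}

\begin{proof}
\emph{Step 1. Functions modulo $\fm$.} Let $\bO=\hO^+/\fm$. Tilting identifies this sheaf with the quotient of $\hO_y^+$ by its topologically nilpotent elements. Let $j\in J$ and $1\leq a\leq r$. For a local section $v$ of $\LL_j$ over $W$, let $\bar v_a\in\bO$ be the reduction of the $a$-th coordinate of $p^mv$ under \eqref{eq:periods}. It depends only on $v$ modulo $p$. The coefficients of the polynomials
\[
\prod_{v\in\LL_j/p}(T-\bar v_a),
\]
for all $j$ and $a$, are global sections $f_1,\dots,f_N\in\Hh^0_v(W,\bO)$.

\emph{Step 2. Descent to a special fiber.} We claim that the pushforward of $\bO$ to the analytic site of $W$ is the perfection of $\cO_W^+/\fm$. The sheaf $\bO$ is perfect, and it is pulled back from the \'etale site \cite[\S3.4]{LNRZ}. So we may compare stalks.

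At a point $x$, the stalk of $\cO_W^+/\fm$ is a valuation ring $\kappa^+$ of the residue field $\kappa$ of the completed residue field of $x$. The stalk of the pushforward consists of the Galois invariants in the integral closure of $\kappa^+$ in $\bar\kappa$. The absolute Galois group at $x$ surjects onto $\mathrm{Aut}(\bar\kappa/\kappa)$, so these invariants form the perfection of $\kappa^+$. This proves the claim.

After raising the $f_i$ to a $p$-power, we may thus assume that they are sections of $\cO_W^+/\fm$. Since $W$ is quasi-compact and separated, they come from functions on $\fW_k$ for some formal model $\fW$. They define a morphism $f\colon\fW_k\to\mathbf{A}^N_k$, which is separated and of finite type.

\emph{Step 3. The valuative criterion.} Let $\eta\in\fW_k$, and let $R$ be a valuation ring of $k(\eta)$ containing $k$ and all the $f_i(\eta)$. We must show that $R$ has a center on $\fW_k$. Choose a geometric point $\Spa(C',\cO_{C'})\to W$ specializing to $\eta$. Extend $R$ to a valuation ring $R'$ of the residue field of $C'$, and let $C'^+\subset\cO_{C'}$ be the preimage of $R'$.

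The variety $Z$ is proper, and $Z_J\to Z$ splits completely over $\Spa(C',C'^+)$. Hence the geometric point extends to a map $\Spa(C',C'^+)\to Z_J$. The elements $\bar v_a$ are integral over $R$, so they lie in $R'$. This says exactly that the extended map lands in $W$. Its reduction $\Spec R'\to\fW_k$ provides the center.
\end{proof}

\subsection{Positivity}

The next two lemmas pull in opposite directions. The first finds a quotient line bundle of a tensor construction on $\LL\otimes\hO$ whose inverse is big. The second shows that such a quotient has a nef model wherever $\LL$ has a lattice.

\begin{lemma}\label{lem:big}
Let $Z_1\subset Z$ be a closed subvariety of positive dimension. There are a birational morphism $\pi\colon Z'\to Z_1$ from a smooth projective variety and a line bundle $M$ on $Z'$ such that:
\begin{enumerate}[label=\upshape(\roman*),leftmargin=*]
\item $M^{-1}$ is big;
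\item $M$ is nef on the fibers of $\pi$;
\item $M\otimes\hO$ is a quotient of $\bigl(\bigotimes_j\bigwedge^{r_j}\LL\bigr)\otimes\hO$ for some finite sequence of integers $r_j\geq 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N$ be the tautological lattice over $Z_1$, and choose a constant lattice $\Lambda\subset N$. Then $E=N/tN$ and $Q=N/\Lambda$ are vector bundles on $Z_1$. The line bundle $(\det Q)^{-1}$ defines a Pl\"ucker embedding of $Z_1$, so it is ample.

At the generic point of $Z_1$, multiplication by $t^j$ gives a surjection $E\to t^jQ/t^{j+1}Q$ for each $j\geq 0$. Choose a resolution $\pi\colon Z'\to Z_1$ on which these extend to surjections of vector bundles $\pi^*E\to E_j$. Put
\[
r_j=\operatorname{rk}E_j,\qquad M=\bigotimes_j\det E_j.
\]
The bundle $\pi^*E$ is trivial on the fibers of $\pi$, which gives (ii).

At the generic point, the $t$-adic filtration of $Q$ identifies $M$ with $\pi^*\det Q$. This identification extends to a morphism $M\to\pi^*\det Q$ on $Z'$. Indeed, lift a local basis of each $E_j$ to sections $e_{j,i}$ of $\pi^*N$. The corresponding generator of $M$ is then sent to the regular section $\bigwedge_{j,i}t^je_{j,i}$. Hence $M^{-1}$ is the twist of the big line bundle $\pi^*(\det Q)^{-1}$ by an effective divisor. This proves (i).

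By Lemma~\ref{lem:descent}, the map $Z'\to\Gr$ is horizontal, and $\LL\otimes\hO=\bS(\pi^*E)$ on $Z'$. Generically, the kernel of $\pi^*E\to E_j$ is the image of $N\cap t^{-j}\Lambda$. This intersection is stable under $t\cdot d$. So $E_j$ is a quotient of $\pi^*E$ as a nilpotent Higgs bundle, and we obtain surjections $\LL\otimes\hO\to\bS(E_j)$. A nilpotent Higgs field on a line bundle is zero, so $\det\bS(E_j)=\det E_j\otimes\hO$. This proves (iii).
\end{proof}

\begin{lemma}\label{lem:nef}
Let $U$ be a quasi-compact separated smooth rigid space over $C$. Let $\mathbf{T}$ be a finite free $\ZZ_p$-local system on $U$, let $M$ be a line bundle, and let $\mathbf{T}\otimes\hO\to M\otimes\hO$ be a surjection. Then, for some $e\geq1$, the bundle $M^{e}$ extends to a line bundle $\cM$ on a formal model $\mathfrak{U}$ of $U$ that has nonnegative degree on every proper curve in $\mathfrak{U}_k$.
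\end{lemma}

\begin{proof}
\emph{Step 1. The model.} Let $M^+\subset M\otimes\hO$ be the image of $\mathbf{T}\otimes\hO^+$, and trivialize $M$ near a point $x\in U$. On rational subsets of an affinoid perfectoid pro-\'etale cover, $M^+$ is generated by a unit of $\hO$. Approximating this unit, we find an \'etale neighborhood $(U',x')$ of $x$ on which $M^+=h\hO^+$ for some $h\in\cO(U')^\times$.

The value group at $x$ has finite index in the value group at $x'$. So there are $e\geq1$ and a unit $a$ near $x$ with $|h(x')|^e=|a(x)|$. Then $(M^+)^{e}=a\hO^+$ near $x'$, and therefore near $x$. By quasi-compactness, one $e$ works on all of $U$. Thus $(M^+)^e$ comes from an invertible $\cO_U^+$-submodule of $M^e$ on the analytic site. This in turn comes from a line bundle $\cM$ on a formal model $\mathfrak{U}$.

\emph{Step 2. Degrees.} Let $\Sigma\subset\mathfrak{U}_k$ be a proper integral curve. Choose a geometric point $\Spa(C',\cO_{C'})\to U$ specializing to its generic point, and let $\kappa$ be the residue field of $C'$. Some vector $v$ in the stalk of $\mathbf{T}$ generates $M^+$ at this point. Its $e$-th power reduces to a nonzero element $s\in\cM\otimes\kappa$.

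Let $R$ be any valuation ring of $\kappa$ containing $k$, with preimage $C'^+\subset\cO_{C'}$. It has a center on $\Sigma$, so the geometric point extends to a map $\Spa(C',C'^+)\to U$. The pullback of $\mathbf{T}$ along this map is constant. Hence $v$ still lands in $M^+$, and $s\in\cM\otimes R$.

Now choose a normal projective variety $Y$ over $k$, with a surjection $Y\to\Sigma$, whose function field is a subfield of $\kappa$ over which $s$ is defined. Every divisorial valuation of $k(Y)$ extends to $\kappa$. So $s$ is a nonzero regular section of the pullback of $\cM|_\Sigma$ to $Y$. It follows that $\deg\cM|_\Sigma\geq0$.
\end{proof}

\subsection{Vanishing of coherent cohomology}

We keep the name of a coherent sheaf on the scheme $Z$ for its pullback to $W$. This pullback is exact, since $W\to Z$ is \'etale.

\begin{proposition}\label{prop:vanishing}
For every coherent sheaf $\cG$ on $Z$ and every $i>0$, we have $\Hh^i(W,\cG)=0$.
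\end{proposition}

\begin{proof}
\emph{Step 1. Reduction to a line bundle on a subvariety.} The statement holds for large $i$, because $W$ is separated and has a finite affinoid cover. By descending induction, we may fix $i>0$ and assume that it holds in degree $i+1$. Then $\cG\mapsto\Hh^i(W,\cG)$ is right exact.

By noetherian induction and d\'evissage, we may assume that $\cG$ is a coherent sheaf on a closed subvariety $Z_1\subset Z$, and that $\Hh^i(W,-)$ vanishes on sheaves supported in a proper closed subset of $Z_1$. Such a $\cG$ is a quotient of a finite sum of line bundles on $Z_1$, so we may assume that it is a line bundle. If $Z_1$ is a point, then $W\times_ZZ_1$ is finite and there is nothing to prove. So let $\dim Z_1>0$.

\emph{Step 2. A divisor $\Delta$.} Take $\pi\colon Z'\to Z_1$ and $M$ from Lemma~\ref{lem:big}, and put $W'=W\times_ZZ'$. Let $A$ be a very ample line bundle on $Z'$. Let $\Delta_0$ be an effective Cartier divisor on $Z_1$ whose ideal lies in the conductor of the normalization. Since $M^{-1}$ is big, Kodaira's lemma gives $a\geq1$ and a divisor $\Delta\geq\pi^*\Delta_0$ with
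\[
\cO(-\Delta)\simeq A\otimes M^{a}.
\]
For $n\geq1$, the sheaf $\mathcal{I}_n=\pi_*\cO(-n\Delta)$ is then a nonzero ideal of $\cO_{Z_1}$.

By Lemma~\ref{lem:big}(ii), the bundle $\cO(-\Delta)$ is $\pi$-ample. So for large $n$ the higher direct images of $\cO(-n\Delta)$ vanish, and relative GAGA gives
\begin{equation}\label{eq:leray}
\Hh^i(W,\cG\otimes\mathcal{I}_n)=\Hh^i\bigl(W',\pi^*\cG(-n\Delta)\bigr).
\end{equation}
The cokernel of $\cG\otimes\mathcal{I}_n\to\cG$ has smaller support. It therefore suffices to show that the right side of \eqref{eq:leray} vanishes for some large $n$.

\emph{Step 3. An ample model of a power of $\cO(-\Delta)$.} The bundle $A$ extends to an ample line bundle on a projective formal model of $Z'$. If a formal model carries an ample extension of a power of $A$, then so does each of its admissible blow-ups: twist a high power by the relatively ample ideal sheaf, which is trivial on the generic fiber.

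The morphism $W'\to Z'$ is \'etale. By flattening \cite[Th.~5.2 and Cor.~5.3]{BL93}, it has a quasi-finite formal model over an admissible blow-up of the model of $Z'$. This morphism is separated, and so it is quasi-affine on special fibers. Therefore $W'$ has a formal model $\fW'$ with a line bundle $\mathcal{L}$ that extends some $A^b$ and is ample on $\fW'_k$.

Now blow up $\fW'$ further, changing $b$ and $\mathcal{L}$ accordingly. We can arrange two more properties. First, $\fW'$ maps to the model $\fW$ of Lemma~\ref{lem:proper}. This map is proper because $W'\to W$ is projective, so $\fW'_k$ is proper over $\mathbf{A}^N_k$. Second, some $M^e$ extends to a line bundle $\cM$ on $\fW'$ of nonnegative degree on all proper curves of $\fW'_k$. This follows from Lemma~\ref{lem:big}(iii) and Lemma~\ref{lem:nef}, since $\LL$ has a $\ZZ_p$-lattice over $W'$.

By Kleiman's theorem, $\cN=\mathcal{L}^{e}\otimes\cM^{ab}$ is ample on the closed fibers of $\fW'_k\to\mathbf{A}^N_k$. Hence it is ample on $\fW'_k$. Its generic fiber is $\cO(-be\Delta)$.

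\emph{Step 4. End of the proof.} For a suitable nonzero $\varpi\in\fm$, the morphism to affine space lifts to $\fW'/\varpi\to\mathbf{A}^N_{\cO_C/\varpi}$. This lift is proper, and $\cN$ is ample on $\fW'/\varpi$. Let $\mathfrak{G}$ be an $\cO_C$-flat coherent sheaf on $\fW'$ with generic fiber $\pi^*\cG$.

Polynomial rings over $\cO_C/\varpi$ are coherent, so the usual proof of Serre vanishing applies to finitely presented sheaves. It shows that $\mathfrak{G}\otimes\cN^l/\varpi$ has no higher cohomology for all sufficiently large and divisible $l$. By flatness, the same holds modulo every power of $\varpi$, and the transition maps on global sections are surjective. So $\mathfrak{G}\otimes\cN^l$ has no higher cohomology on $\fW'$. Inverting $\varpi$, we see that \eqref{eq:leray} vanishes for $n=bel$.
\end{proof}

\section{The dimension bound}\label{sec:bound}

It remains to combine the vanishing theorem with the contractibility of the building, and to draw the consequences.

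\subsection{Cohomological dimension}

\begin{theorem}\label{thm:core}
Let $D$ be a free $B_e$-module of rank $r\geq1$ and let $Z\subset\Gr$ be an admissible variety. Then $\dim Z\leq r-1$.
\end{theorem}

\begin{proof}
We work on the \'etale site of the rigid space $Z$, and write $\ZZ[U]$ for the free abelian sheaf on an object $U$. For each $m$, the alternating sums of the projections make the sheaves
\[
\mathcal{C}_{m,q}=\bigoplus_{|J|=q+1}\ZZ[W_{J,m}],\qquad 0\leq q\leq r-1,
\]
into a chain complex $\mathcal{C}_m$ with an augmentation $\mathcal{C}_m\to\ZZ$. The stalks of $\colim_m\mathcal{C}_m$ are the simplicial chain complex of the Bruhat--Tits building of $\SL_r(\QQ_p)$. The building is contractible, so $\colim_m\mathcal{C}_m\to\ZZ$ is a quasi-isomorphism.

Since $Z$ is quasi-compact and quasi-separated, \'etale cohomology commutes with this filtered colimit. Hence $1\in\Hh^0(Z,\ZZ)$ lifts to $\Hh^0(Z,\mathcal{C}_m)$ for some $m$. In other words, $\ZZ$ is a retract of $\mathcal{C}_m$ in the derived category.

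Let $\cG$ be a coherent sheaf on $Z$. \'Etale and analytic cohomology agree for coherent sheaves, so $\RG(Z,\cG)$ is a retract of $\mathrm{RHom}(\mathcal{C}_m,\cG)$. The latter is computed by a spectral sequence with
\[
\mathrm{E}_1^{q,i}=\bigoplus_{|J|=q+1}\Hh^i(W_{J,m},\cG).
\]
By Proposition~\ref{prop:vanishing}, these terms vanish unless $i=0$ and $0\leq q\leq r-1$. Therefore $\Hh^n(Z,\cG)=0$ for $n\geq r$, and by GAGA the same is true in algebraic cohomology.

On the other hand, a projective variety of dimension $d$ has $\Hh^d(Z,\cO(-l))\neq0$ for large $l$. We conclude that $d\leq r-1$.
\end{proof}

By Example~\ref{ex:minuscule}, this contains Theorem~\ref{thm:grassmannian}. Together with Proposition~\ref{prop:period}, it proves Theorem~\ref{thm:main}.

\subsection{Minimal rank and hyperplane sections}

\begin{proof}[Proof of Corollary~\ref{cor:minimal}]
Since $X$ has Picard number one, every morphism from $X$ to a projective variety is finite or constant. If $\LL$ is nilpotent of rank $r\leq n$, then the morphism $g$ of Theorem~\ref{thm:main} is not finite. So it is constant, and $\LL$ is trivial.

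Conversely, let $f\colon X\to\PP^n$ be finite. The local system $f^*\LL_\GH$ has rank $n+1$ and is nilpotent by Lemma~\ref{lem:nilpotent}(iii). Suppose that it were trivial. By \eqref{eq:constants}, a basis would consist of constant sections of $\cO(1/(n+1))$. The modification that they generate would then be independent of the point of $X$. This is impossible, because $f$ is not constant.

Finally, the varieties in the last assertion are simply connected, have Picard number one, and have no nonzero symmetric differentials. So all their local systems are nilpotent by Lemma~\ref{lem:nilpotent}(i).
\end{proof}

For the Lefschetz theorem we need Sommese's extension theorem \cite[Prop.~III]{Som76}. Let $H$ be a smooth ample divisor in a smooth projective variety $X$ over an algebraically closed field of characteristic zero. The theorem says that every surjection from $H$ onto a projective variety $Z$ with $\dim Z\leq\dim H-2$ extends to a morphism $X\to Z$.

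\begin{proof}[Proof of Theorem~\ref{thm:lefschetz}]
Since $\dim H\geq2$, the divisor $H$ is connected and simply connected by the classical Lefschetz theorem. Restriction preserves nilpotence, by functoriality of the Sen operator.

\emph{Step 1. Essential surjectivity.} Let $\LL$ be a nilpotent local system of rank $r$ on $H$. By Proposition~\ref{prop:period} and Theorem~\ref{thm:core}, we have $\LL\simeq g^*\LL_Z$ for a surjection $g\colon H\to Z$ onto an admissible variety with $\dim Z\leq r-1\leq\dim H-2$. By Sommese's theorem, $g$ extends to $\bar g\colon X\to Z$. Then $\bar g^*\LL_Z$ extends $\LL$, and it is nilpotent by Lemma~\ref{lem:nilpotent}(iii).

\emph{Step 2. Full faithfulness.} Restriction is faithful because $X$ is connected. Let $\LL$ and $\LL'$ be nilpotent local systems of rank $r$ on $X$, with data $(D,g)$ and $(D',g')$ as in Proposition~\ref{prop:period}. Let $\alpha\colon\LL|_H\to\LL'|_H$ be an isomorphism. By \eqref{eq:constants} applied to $H$, we have $D=\Hh^0_v(H,\LL\otimes\BB_e)$, and likewise for $D'$. So $\alpha$ identifies $D$ with $D'$, and under this identification $g|_H=g'|_H$. To extend $\alpha$, it suffices to show that $g=g'$.

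Let $F$ be an irreducible component of a fiber $g^{-1}(z)$ over a closed point. By Theorem~\ref{thm:core}, we have $\dim F\geq\dim X-(r-1)\geq3$. So $F\cap H$ is nonempty, and $g'$ maps it to $z$. Suppose that $g'(F)\neq\{z\}$. Then $g'(F)$ has positive dimension, and we can choose a hyperplane section of it that avoids $z$. Its preimage in $F$ has positive dimension and is disjoint from $H$. This contradicts the ampleness of $H$. Hence $g$ and $g'$ agree on all closed points, and so $g=g'$.
\end{proof}

\end{document}
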